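\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Eis}{Eis}
\newcommand{\A}{\mathbb A}
\newcommand{\oo}{\mathfrak o}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bW}{\mathbf W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\lec}{\preccurlyeq}
\newcommand{\bs}{\backslash}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Level aspect subconvexity with a rank-independent saving]{Subconvexity for standard $L$-functions in the level aspect, with a saving independent of the rank}
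\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a unitary cuspidal representation $\pi$ of $\GL_n$ over a number field we prove $L(\pi,\frac12)\ll C(\pi)^{1/4+\eps}D^{-\delta}$, where $D$ measures the wild ramification shared by all local parameters of $\pi$. The exponent $\delta>0$ depends neither on $n$ nor on the field. The places dividing $D$ may vary, no parity condition is needed, and $\pi$ is arbitrary at all other places.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over a number field $F$, with analytic conductor $C(\pi)$. The convexity bound reads $L(\pi,\frac12)\ll C(\pi)^{1/4+\eps}$. Our starting point is the following theorem of Hu and Nelson.

\begin{theorem}[{\cite[Theorem 1.2]{HN}}]\label{thm:HN}
Let $F=\mathbb Q$, and fix $n$ and $c_0>0$. Suppose that the archimedean parameters of $\pi$ satisfy $c_0T_\infty\le 1+|\lambda_j|\le T_\infty$, and that $\pi_p$ is uniform at depth $\mathfrak q_p^2$ for each $p$ in a finite set $S$. Put $T_f=\prod_{p\in S}[\mathbb Z_p:\mathfrak q_p]^2$ and $T=T_\infty T_f$. Then, for some $\delta_n>0$,
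\[
L(\pi,\tfrac12)\ll T^{n/4-\delta_n}C(\pi^S)^{1/2},
\]
where $C(\pi^S)$ is the conductor at the primes outside $S$.
\end{theorem}

The case $S=\emptyset$ is due to Nelson \cite{N}, and Yang \cite{Y} improved the exponent in the $t$-aspect. Related bounds for unitary groups appear in \cite{N0,Ma,HN0}. For $n\le2$ see Michel--Venkatesh \cite{MV}, and for twists on $\GL_3$ see Munshi \cite{Mu}. The general-rank results all use Hecke amplification, and the explicit savings decay polynomially in $n$. We use a different mechanism, whose saving does not decay.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
&\textbf{Aspect}&\textbf{Saving over $T^{n/4}$}\\ \hline
\cite{N}&spectral&$T^{\delta_n}$, $\delta_n\asymp n^{-4}$\\ \hline
\cite{Y}&$t$-aspect&$T^{\delta_n}$, $\delta_n\asymp n^{-2}$\\ \hline
\cite{HN}&hybrid, square level&$T^{\delta_n}$, $\delta_n$ not specified\\ \hline
Corollary \ref{cor:HN}&level&$T^{\delta}$, $\delta$ absolute\\ \hline
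\end{tabular}
\end{center}

\subsection{Depth at finite places}
Let $v$ be a finite place, with residue field of size $q_v$. We call $\pi_v$ \emph{$k$-deep} if every member of its supercuspidal support has Moy--Prasad depth at least $k$. Equivalently \cite{ABPS}, all $n$ slopes of its Langlands parameter are at least $k$. For $k>0$ this implies $L(\pi_v,s)=1$ and $C(\pi_v)\ge q_v^{n(k+1)}$. Here are some examples.
\begin{itemize}
\item A principal series is $k$-deep when all inducing characters have conductor exponent at least $k+1$. These exponents may be odd or unequal.
\item In particular, the twist of an unramified representation by a character of conductor exponent $k+1$ is $k$-deep.
\item Every supercuspidal representation of depth at least $k$ is $k$-deep.
\item A representation that is uniform at depth $\mathfrak p^{2e}$ in the sense of \cite{HN} is $(2e-1)$-deep (Lemma \ref{lem:uniform}).
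\end{itemize}

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. Let $F$ be a number field, and let $\pi$ be a representation of $\GL_n(\A_F)$ that is an isobaric sum of unitary cuspidal representations. Let $S$ be a finite set of finite places. Suppose that $\pi_v$ is $k_v$-deep for each $v\in S$, with $k_v\ge1$ an integer, and put $D=\prod_{v\in S}q_v^{k_v}$. Then
\[
L(\pi,\tfrac12)\ll_{F,n,\eps}C(\pi)^{1/4+\eps}D^{-\delta}.
\]
For $n$ larger than an absolute constant $n_0$, one may take $\delta=1/177$.
\end{theorem}

The bound is subconvex whenever $D$ exceeds a fixed power of $C(\pi)$, however small that power is. The examples above give two corollaries.

\begin{corollary}\label{cor:HN}
Under the hypotheses of Theorem \ref{thm:HN},
\[
L(\pi,\tfrac12)\ll \bigl(T^nC(\pi^S)\bigr)^{1/4+\eps}\,T_f^{-\delta/2}.
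\]
In particular, for bounded $T_\infty$ and large $n$ the bound is $T^{n/4-1/354+\eps}C(\pi^S)^{1/4+\eps}$.
\end{corollary}

Together with \cite{N}, which covers the range where $T_f$ is at most a small power of $T_\infty$, this implies Theorem \ref{thm:HN}.

\begin{corollary}
Let $\chi$ be a unitary Hecke character whose finite conductor $\mathfrak q$ is coprime to that of $\pi$. Then, uniformly in $\pi$ and $\chi$,
\[
L(\pi\otimes\chi,\tfrac12)\ll_{F,n,\eps}\bigl(C(\pi)C(\chi)^n\bigr)^{1/4+\eps}\,\mathrm N(\mathfrak q/\operatorname{rad}\mathfrak q)^{-\delta}.
\]
\end{corollary}

For example, a Dirichlet character of conductor $p^2$ saves $p^{\delta}$ in every rank.

\begin{remark}
One would most like to have $L(\pi,\frac12)\ll C(\pi)^{1/4-\delta}$ for all $\pi$, with $\delta$ absolute. We do not prove this. Our method gains nothing from archimedean places or from places of depth zero, so it says nothing about twists of prime conductor. The constant $n_0$ is large and not optimized, and for small $n$ our exponent is weaker than those known in special cases.
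\end{remark}

\subsection{Sketch of proof}
Write $C=C(\pi)$. We work on an auxiliary group $\GL_m$, where $m>n$ is chosen in terms of $C$ and $D$. We take a pseudo-Eisenstein series $E$ on $\GL_m$ and pair its Whittaker function with a function built from $\pi$. The result is essentially $L(\pi,\frac12)^m$. Cauchy--Schwarz then gives
\[
|L(\pi,\tfrac12)|^{2m}\lessapprox C^{m/2}\cdot\frac{\#\mathcal A}{V}.
\]
Here $V$ is the number of lattice vectors $x$ in a certain adelic box, $\mathcal A$ is a subset of these vectors, and $\#\mathcal A$ is averaged over lattices with the weight $|E|^2$. The trivial bound $\#\mathcal A\le V$ recovers convexity.

The automorphy of $\pi$ enters through one Poisson summation. It shows that each $x\in\mathcal A$ has a companion $u$ in the dual lattice, of size $O(C)$. At $v\in S$ we may identify $x$ and $u$ with elements of $F_v[\theta]/(\theta^m)$. Stability of $\gamma$-factors then shows that $u$ is congruent to a fixed multiple of $x^{-1}$. Since inversion is nonlinear, $\mathcal A$ has few additive quadruples, and so $\#\mathcal A\lessapprox V^{1/2}$. We can arrange that $V\approx D^{m/44}$. The saving is thus linear in $m$ in the exponent, and survives taking $2m$-th roots.

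Several ingredients come from earlier work. The vectors of \S\ref{sec:Whit} generalize those of \cite[\S\S3--4]{HN} to irrational points of the building; compare also \cite{PS}. The completed pseudo-Eisenstein series, and the idea of estimating them against mirabolic theta series, are from \cite{N} and \cite[\S6]{HN}. Proposition \ref{prop:arch} is a soft substitute for the analytic newvectors of Jana--Nelson \cite{JN}. Counting additive relations among reciprocals is a familiar device; see for instance \cite{BG}.

\subsection{Organization of the paper}
Notation and quoted results are in \S\ref{sec:not}. The local vectors on $\GL_m$ are constructed in \S\ref{sec:Whit}, and those attached to $\pi$ in \S\ref{sec:pi}. In \S\ref{sec:Eis} we estimate the Eisenstein series, in \S\ref{sec:count} we bound $\#\mathcal A$, and in \S\ref{sec:proof} we deduce Theorem \ref{thm:main}. Two elementary lemmas are proved in the appendix.

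\section{Basic notations}\label{sec:not}

\subsection{Global}
Let $\A$ be the adele ring of $F$ and $\psi$ the standard character of $\A/F$. Write $G_j=\GL_j$. Let $N_j$ be its upper unipotent subgroup, on which $\psi(u)=\psi(\sum u_{i,i+1})$. Let $e_i$ be the standard row vectors and $e_i^*$ the standard columns, and let $P_j$ be the stabilizer of $e_j$. We embed $G_j$ in larger groups as the upper left block, and omit the index when $j=m$. We write $B^-$ for the lower Borel subgroup and $[H]=H(F)\bs H(\A)$. The groups $P_j$ carry right Haar measures.

For a function $\varphi$ on $[P]$, put $W_\varphi(p)=\int_{[N]}\varphi(up)\bar\psi(u)\,du$. Fourier expansion along successive columns gives Bessel's inequality
\begin{equation}\label{eq:bessel}
\int_{N(\A)\bs P(\A)}|W_\varphi|^2\le\int_{[P]}|\varphi|^2,
\end{equation}
with equality if the expansion has no degenerate terms. For $\varphi\geq0$ on $P(F)\bs G(\A)$, and any choice of $g_x$ with $e_mg_x=x$, we have
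\begin{equation}\label{eq:unfold}
\int_{[G]}\sum_{\gamma\in P(F)\bs G(F)}\varphi(\gamma g)|\det g|\,dg
=\mathrm{const}\cdot\int_{\A^m}\int_{[P]}\varphi(pg_x)\,dp\,dx.
\end{equation}

We make four reductions.
\begin{enumerate}
\item It suffices to treat $n\ge n_0$. For smaller $n$, apply the result to the isobaric sum of $n_0$ copies of $\pi$, at the cost of dividing $\delta$ by $n_0$.
\item We may assume that the cuspidal constituents of $\pi$ are pairwise non-isomorphic. Indeed, we can twist them by $|\cdot|^{i\tau_j}$ and let $\tau_j\to0$, as the bound is uniform. Every global Whittaker function of $\pi$ then comes from a cusp form or an Eisenstein series \cite{Sh}.
\item By the convexity bound, we may assume that $C$ is large and $D\ge C^{\eps_0}$ for a fixed $\eps_0>0$. Then $L(\pi,s)$ is entire.
\item We may assume that $k_v>30\val_v(2)$ for all $v\in S$, since discarding the other places changes $D$ by a bounded factor.
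\end{enumerate}
Throughout, $\rho>0$ is a small fixed number, and $A\lec A'$ means $A\ll C^{O(\rho)}A'$. The constant in $O(\rho)$ depends only on $F,n,\eps_0$, and the one in $\ll$ may also depend on $\rho$. Note that $O(1)^{\#S}\lec1$.

\subsection{Local}
At a finite place, $\oo$ is the ring of integers, $\mathfrak p$ its maximal ideal and $\vol(\oo)=1$. We describe local constructions for unramified $\psi_v$. At the finitely many remaining places they are to be conjugated by a fixed diagonal matrix that makes $\psi_v$ unramified on $N$. This changes only bounded factors, which we suppress. We use the following known facts.

\smallskip\noindent\textbf{(F1) Kirillov model} \cite{BZ,Be,Ba}. A Whittaker function of an irreducible generic representation of $G_j(F_v)$ is determined by its restriction to $P_j$. For finite $v$, every smooth $\psi$-equivariant function on $P_j$ of compact support modulo $N_j$ occurs as such a restriction. The corresponding vectors are killed by all degenerate Whittaker functionals. For unitary representations, the restrictions are dense in $L^2(N_j\bs P_j,\psi)$, and this norm is $G_j$-invariant. Hence
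\begin{equation}\label{eq:kir}
\int_{N_j\bs G_j}|W(g)|^2\Phi(e_jg)|\det g|\,dg=\mathrm{const}\cdot\|W\|^2\int\Phi .
\end{equation}

\smallskip\noindent\textbf{(F2) Local functional equation} \cite{JPSS,J}. Let $W_i$ lie in the $\bar\psi$-Whittaker model of $\pi_v$, and let $\Phi_i$ be Schwartz functions on $F_v^n$. Put $\hat\Phi(w)=\int\Phi(x)\psi(xw)\,dx$, with $w$ a column, and
\begin{equation}\label{eq:f}
f(g)=\sum_iW_i(g)\Phi_i(e_ng)|\det g|^{1/2},\qquad
f^\sharp(g)=\sum_iW_i(g)\hat\Phi_i(g^{-1}e_1^*)|\det g|^{-1/2}.
\end{equation}
Let $\tau$ be an irreducible generic representation of $G_n(F_v)$ with central character $\omega_\tau$, and let $W'$ be a $\psi$-Whittaker function of $\tau$. Then, by meromorphic continuation,
\[
\int_{N_n\bs G_n}f^\sharp W'|\det|^{z-1/2}=\pm\omega_\tau(\pm1)\,\gamma(z,\pi_v\times\tau)\int_{N_n\bs G_n}fW'|\det|^{z-1/2},
\]
with signs independent of $\tau$. (This is the usual form after substituting $g\mapsto w_0{}^tg^{-1}$, with $w_0$ the long Weyl element.)

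\smallskip\noindent\textbf{(F3) Stability} (\cite[Th\'eor\`eme 4.6]{DH}, with depth preservation \cite{ABPS}). If $\pi_v$ is $k$-deep with $k>0$, there exists $c_v\in F_v^\times$ with $|c_v|^{-1}=C(\pi_v)$ such that
\[
\gamma(z,\pi_v\times\tau)=\eps(z,\pi_v)^n\omega_\tau(c_v)\qquad\text{for all $\tau$ as above of depth less than $k/2$.}
\]

\smallskip\noindent\textbf{(F4) Size of the parameters.} Write $L(\pi_v,s)=\prod_{i\le n}(1-\alpha_{v,i}q_v^{-s})^{-1}$. By \cite{MS}, $|\alpha_{v,i}|\le q_v^{1/2-1/(n^2+1)}$, and the archimedean parameters satisfy $\Re\lambda_j\ge-\frac12+\frac1{n^2+1}$. Li's bound \cite{Li}, applied to the Rankin--Selberg squares of the constituents of $\pi$, then gives
\[
\prod_{v<\infty}\prod_{i,j}\bigl(1-\alpha_{v,i}\bar\alpha_{v,j}q_v^{-1-\rho}\bigr)^{-1}\lec1 .
\]

\section{Localized Whittaker functions}\label{sec:Whit}

\subsection{Filtrations and parameters}
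Let $m\ge n+2$, and let $\eta\in[n^{-1/2},2n^{-1/2}]$ be irrational. Both are chosen in Lemma \ref{lem:par}. For $v\in S$ put
\[
d=k_v(\tfrac12-\eta),\quad r=1+d,\quad b=\tfrac d2,\quad a=\tfrac3{22}b,\quad \lambda=b-2a=\tfrac8{11}b,
\]
adding a subscript $v$ when necessary. Set $B=\prod_{v\in S}q_v^{b_v}=D^{1/4-\eta/2}$. Define
\[
\fg_t=\{X\in M_m(F_v):\val X_{ij}\ge t-r(j-i)\},\qquad K=1+\fg_b .
\]
Then $\fg_t\fg_{t'}\subseteq\fg_{t+t'}$. For $t>0$ the group $1+\fg_t$ is a Moy--Prasad subgroup and has an Iwahori factorization. We use the same notation in smaller ranks.

Let $\theta$ be the matrix with ones just below the diagonal and zeros elsewhere. Since $d$ is irrational, we have $\fg_b=\fg_{b+}$, and
\begin{equation}\label{eq:dual}
\lceil b+rl\rceil+\lceil b-r(l+1)\rceil=0\qquad(l\in\mathbb Z).
\end{equation}
The function $\psi(\operatorname{tr}\theta X)$ is trivial on $\fg_{d+}$. Hence $\chi(1+X)=\psi(\operatorname{tr}\theta X)$ is a character of $K$. It is trivial on $1+\fg_{d+}$ and on $K\cap B^-$, and equals $\psi$ on $K\cap N$. Put
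\[
\omega_v=\vol(K\cap N)^{-1},\qquad \omega=\prod_{v\in S}\omega_v .
\]
By \eqref{eq:dual}, $\vol(N\bs N(K\cap P))\asymp\omega_v$.

Let $I_t=F_v[\theta]\cap\fg_t$. It consists of the $z=\sum_{i<m}z_i\theta^i$ with $\val z_i\ge t+ri$ for all $i$. We identify $F_v[\theta]$ with rows by $z\mapsto e_mz$, and with columns by $z\mapsto ze_1^*$. Note that $Ke_1^*=(1+I_b)e_1^*$. Define
\[
\ord z=\min_i\bigl(\val z_i-ri+\lambda i/m\bigr),\qquad L_t=\{z\in I_a:\ord z\ge t\}.
\]
A \emph{profile} is a tuple $t=(t_v)_{v\in S}$ such that each $t_v\in[a_v,b_v-a_v]$ is a value of $\ord$ or equals $b_v-a_v$, and such that $\prod_vq_v^{t_v}\ge B^{1/2}$.

For a family of lattices $L=(L_v)_{v\in S}$ of the form $L_v=\bigoplus_i\mathfrak p^{\nu_{v,i}}\theta^i$, and for $0\le j\le m$, put
\[
\vol_j(L)=\prod_{v\in S}\ \prod_{i=m-j}^{m-1}q_v^{-\nu_{v,i}},\qquad \cV_j(L)=C^{j/2}\vol_j(L),\qquad \cN=\vol_m(I_a)^{-1}.
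\]

\begin{lemma}\label{lem:par}
One can choose $\eta$ and $m\ll1/\eps_0$ so that the following hold, with absolute constants in $O(\eta m)$.
\begin{enumerate}
\item $\cV_m(I_a)\asymp B^{m/11}D^{O(\eta m)}$, and $\cV_j(I_a)\ll1$ for $0\le j<m$.
\item $\cV_j(I_{2a})\ll B^{-m/22}D^{O(\eta m)}$ for $1\le j\le m$.
\item $\cV_j(L_t)\ll D^{O(\eta m)}$ for $1\le j\le m$ and every profile $t$.
\end{enumerate}
\end{lemma}

The proof is in the appendix, and we fix such a choice. Each $t_v$ has $O(mk_v)$ possible values, so the number of profiles is $\lec1$.

\subsection{Concentration}

\begin{lemma}\label{lem:conc}
Let $v\in S$, and let $W$ satisfy $W(ugk)=\psi(u)\chi(k)W(g)$ for $u\in N$ and $k\in K$. Then $W|_P$ is supported on $N(K\cap P)$.
\end{lemma}

\begin{proof}
Suppose that $W(h)\ne0$ with $h\in G_j$ and $j<m$. Let $u\in K\cap N$ have entries $x_1,\dots,x_j$ above the diagonal in column $j+1$, and no others. Computing $W(hu)$ in two ways gives $\psi((e_jh-e_j)x)=1$ whenever $\val x_i\ge b-r(j+1-i)$ for all $i$. By \eqref{eq:dual}, the last row of $h$ is therefore the last row of some $k\in K\cap G_j$. Thus $hk^{-1}\in P_j\subset NG_{j-1}$. Descending induction on $j$ finishes the proof.
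\end{proof}

\subsection{Sections}
For $s\in\mathbb C^m$, let $I(s)$ be the normalized induction of $|\cdot|^s$ from $B^-$. For $v\in S$, define $\phi_{s,v}\in I_v(s)$ to be supported on $B^-K$, with $\phi_{s,v}(k)=\omega_v\chi(k)$ for $k\in K$. Put
\[
W_{s,v}(g)=\int_N\phi_{s,v}(ug)\bar\psi(u)\,du ,
\]
which is entire in $s$.

\begin{lemma}\label{lem:sec}
The section $\phi_{s,v}$ is right-invariant under $1+I_a$. The restriction $W_{s,v}|_P$ is supported on $N(K\cap P)$, where $W_{s,v}(uk)=\psi(u)\chi(k)$. Moreover, $W_{s,v}$ is symmetric in $s$.
\end{lemma}

\begin{proof}
An element of $1+I_a$ lies in $B^-$, has unit diagonal entries, normalizes $K$ and fixes $\chi$. This gives the invariance. Since $B^-K\cap N=K\cap N$, we have $W_{s,v}(1)=1$, and Lemma \ref{lem:conc} gives the restriction to $P$. For unitary $s$, the representation $I_v(s)$ is irreducible and its isomorphism class is symmetric in $s$. The symmetry now follows from (F1) and analytic continuation.
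\end{proof}

For $v\notin S$, including archimedean $v$, let $\phi_{s,v}$ be the spherical section with $\phi_{s,v}(1)=1$. Let $W_{s,v}$ be its Jacquet integral multiplied by $\prod_{i<j}\zeta_v(1+s_j-s_i)$. This is again entire and symmetric in $s$. For $\Re s_i>-\frac12$,
\begin{equation}\label{eq:stade}
\int_{N\bs G}|W_{s,v}(g)|^2\Phi^0_v(e_mg)|\det g|\,dg=\mathrm{const}\cdot\prod_{i,j}\zeta_v(1+s_i+\bar s_j).
\end{equation}
Here $\Phi_v^0$ is $1_{\oo^m}$ or the standard Gaussian, and the constant is $1$ at finite places; see \cite{St,HJ} for the archimedean case.

\section{Test functions attached to $\pi$}\label{sec:pi}

We call a function $f$ on $G_n(F_v)$ \emph{admissible} if it has the form \eqref{eq:f}. At archimedean places we also allow convolutions of such functions with elements of $C_c^\infty(G_n(F_v))$, in which case the sum over $i$ includes an integral. We say that $f$ has \emph{Fourier support} in $Y$ if $\sum_i\hat\Phi_i(w)W_i=0$ for all $w\notin Y$.

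For $v\notin S$, choose $c_v\in F_v^\times$ with $|c_v|^{-1}=C(\pi_v)$, and with $c_v=1$ at the unramified finite places. For $v\in S$, take $c_v$ from (F3). The resulting idele $c$ has $|c|=C^{-1}$.

\subsection{Places in $S$}
In this subsection $K$ and $\chi$ are taken in rank $n$. Let $f_v$ be supported on $N_nK$, with $f_v(uk)=\bar\psi(u)\bar\chi(k)$.

\begin{proposition}\label{prop:S}
The function $f_v$ is admissible. After possibly changing the sign of $c_v$, it has Fourier support in $c_v^{-1}Ke_1^*$. In \eqref{eq:f} we may arrange that $\Phi_i(0)=0$, and that $W_i(\cdot\,g)|_{P_n}$ has compact support modulo $N_n$ whenever $\Phi_i(e_ng)\ne0$.
\end{proposition}

\begin{proof}
By (F1), on each coset $P_ng$ the function $f_v$ agrees with a Whittaker function of $\pi_v$. By smoothness, it does so on neighbouring cosets too. Partitioning $e_nK$ into small open sets gives \eqref{eq:f} with the stated properties.

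By (F1), the equivariant map $\sum W_i\otimes\Phi_i\mapsto f$ is injective. So $f_v^\sharp$, like $f_v$, is invariant under $1+\fg_{d+}$. Both functions therefore pair trivially with every $\tau$ of depth greater than $d$. For the remaining $\tau$ we may use (F3), because $d<k_v/2$. Absorbing a sign into $c_v$, we find from (F2) a constant $\epsilon_v$ such that
\[
f_v^\sharp(g)-\epsilon_vf_v(c_v^{-1}g)
\]
pairs trivially with all $W'|\det|^{z-1/2}$, for all generic $\tau$.

On each set where $|\det g|$ is constant, this difference has compact support modulo $N_n$. Indeed, in Iwasawa coordinates smoothness bounds $|t_i/t_{i+1}|$ from above, and the support of $\hat\Phi_i$ bounds $|t_1|$ from below. Comparing Laurent coefficients in $q_v^{-z}$ and using the completeness of Whittaker functions \cite[Lemme 3.2]{JPSS0}, we conclude that the difference is zero.

Thus $f_v^\sharp(g)\ne0$ forces $g^{-1}e_1^*\in c_v^{-1}Ke_1^*$. For nonzero $w$ outside this set, the Whittaker function $\sum_i\hat\Phi_i(w)W_i$ vanishes on a coset of the stabilizer of $e_1^*$. It is therefore zero, by (F1) for the contragredient. The case $w=0$ follows by continuity.
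\end{proof}

\subsection{Other finite places}
Let $v\notin S$ be finite. Let $W^\circ$ be the newvector of $\pi_v$ with $W^\circ(1)=1$. Take $\Phi$ to be the characteristic function of $\oo^n$ if $\pi_v$ is unramified, and of $e_n+c_v\oo^n$ otherwise. Let $f_v$ be the sum of the distinct right $G_n(\oo)$-translates of $W^\circ(g)\Phi(e_ng)|\det g|^{1/2}$.

Then $f_v$ is spherical and admissible, with Fourier support in $c_v^{-1}\oo^n$. Let $\varpi$ be a uniformizer. By the formulas of Shintani, Matringe and Miyauchi \cite{Mat,Miy}, the value $f_v(\varpi^\mu)$ vanishes unless $\mu_1\ge\dots\ge\mu_n\ge0$. In that case
\begin{equation}\label{eq:schur}
f_v(\varpi^\mu)=\delta_n^{1/2}(\varpi^\mu)\,|\det\varpi^\mu|^{1/2}\,s_\mu(\alpha_v),
\end{equation}
where $\delta_n$ is the modular character of the upper Borel subgroup and $s_\mu$ is the Schur polynomial.

\subsection{Archimedean places}

\begin{proposition}\label{prop:arch}
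Let $v$ be archimedean, and fix a nonzero spherical $f_0\in L^2(N_n\bs G_n,\psi)$. There is a spherical admissible $f_v$, with Fourier support in a set $\{w:\|c_vw\|\ll1\}$, such that
\[
\Bigl|\int f_vf_0\Bigr|\gg1,\qquad \int|f_v|^2(1+|\det|)\ll1 .
\]
The implied constants do not depend on $\pi_v$.
\end{proposition}

\begin{proof}
By \eqref{eq:kir} and its analogue for $e_1^*$, the map $f\mapsto f^\sharp$ extends to a multiple of a unitary operator on $L^2(N_n\bs G_n,\bar\psi)$. For tempered $\tau$, both integrals in (F2) converge absolutely at $z=\frac12$. So in the spherical Whittaker--Plancherel decomposition \cite[Ch.~15]{Wa}, with parameter $t\in\mathbb R^n$, this operator is multiplication by $\pm\prod_j\gamma(\frac12+it_j,\pi_v)$. Stirling's formula and (F4) give, uniformly in $\pi_v$,
\[
\gamma(\tfrac12+it,\pi_v)=|c_v|^{it}e^{i\vartheta(t)},\qquad \vartheta\text{ real},\quad\vartheta'(t)\ll\log(2+|t|).
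\]
The factors $|c_v|^{it_j}$ amount to a central translation, and the functions $e^{i\vartheta}$ are equicontinuous on compact sets. Hence, for a fixed spherical $f'$, the functions $g\mapsto f'^\sharp(c_vg)$ lie in a compact subset of $L^2$ as $\pi_v$ varies.

Consequently there is an $R$, independent of $\pi_v$, such that half the mass of $f'^\sharp$ lies on $\|c_vg^{-1}e_1^*\|<R$. Cut off to this set and approximate. We obtain an admissible $f_1$ with Fourier support in $\|c_vw\|\le R$, such that $\|f_1\|\le1$ and $|\langle f_1,f'\rangle|\ge\|f'\|/2$.

Now let $\kappa$ be a radial Schwartz function on $F_v^n$ with $\hat\kappa$ compactly supported. Let $\alpha\in C_c^\infty(G_n(F_v))$ be bi-invariant under the maximal compact subgroup. Define
\[
Tf(g)=\int\alpha(h)\,\kappa(e_ngh)f(gh)\,dh .
\]
Fix $\kappa$ and $\alpha$ so that $f':=T^*\bar f_0\ne0$, and put $f_v=Tf_1$. This function is spherical and admissible, has the required Fourier support, and satisfies $\int f_vf_0=\langle f_1,f'\rangle$.

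All right derivatives of $f_v$ have bounded $L^2$-norm against any power of $1+\|e_ng\|$. By $N_n$-equivariance, derivatives control the ratios $|t_i/t_{i+1}|$ of Iwasawa coordinates. Since $\det t=t_n^n\prod_i(t_i/t_{i+1})^i$, the last estimate follows.
\end{proof}

\subsection{The global support property}
We extend each $f_v$ to a left $(N,\bar\psi)$-equivariant function $\bW_v$ on $P(F_v)$. It is supported on $NG_n\Omega_v$ and given by
\[
\bW_v(hk)=f_v(h)|\det h|^{(m-n-1)/2}\,\xi_v(k)\qquad(h\in G_n,\ k\in\Omega_v),
\]
with the following choices.
\begin{itemize}
\item For $v\in S$, take $\Omega_v=K\cap G_{m-1}$ and $\xi_v=\bar\chi$.
\item For the other finite $v$, take $\Omega_v=G_{m-1}(\oo)$ and $\xi_v=1$.
\item For archimedean $v$, take $\Omega_v$ to consist of the products $tk$. Here $k$ lies in the maximal compact subgroup of $G_{m-1}$, and $t$ lies in a fixed compact set of positive diagonal matrices of $G_{m-1}$ with $t_1=\dots=t_n=1$. We let $\xi_v(tk)$ be a fixed bump function of $t$.
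\end{itemize}

Put $s^\circ=(-\frac12+\rho,\dots,-\frac12+\rho)$. At an archimedean place, define
\[
Z_v(s)=\int_{N\bs P}\bW_vW_{s,v}.
\]
By \eqref{eq:stade} and Cauchy--Schwarz, $Z_v(s^\circ)=\int f_vf_0$ for a spherical $L^2$-function $f_0$ independent of $\pi$. For a suitable $\xi_v$ we have $f_0\neq0$. We use this $f_0$ in Proposition \ref{prop:arch}, so that $|Z_v(s^\circ)|\gg1$. By \eqref{eq:stade} again, $Z_v$ is symmetric, holomorphic and uniformly bounded on $-\frac12+\frac\rho2\le\Re s_i\le2$.

Let $\bW=\prod_v\bW_v$. From \eqref{eq:schur}, Cauchy's identity and (F4) we obtain
\begin{equation}\label{eq:norm}
\int_{N(\A)\bs P(\A)}|\bW|^2|\det|^{\rho}\lec\omega .
\end{equation}

Let $\mathcal Y=\prod_v\mathcal Y_v$, where $\mathcal Y_v$ is $(1+I_b)e_1^*$ for $v\in S$, is $\oo^m$ at the other finite places, and is a large fixed ball at the archimedean places. Define
\[
\cS=\{p\in P(\A):\ c\,p^{-1}u\in\mathcal Y\text{ for some column }u\in F^m\}.
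\]
This set is left $P(F)$-invariant.

\begin{proposition}\label{prop:supp}
Let $\varphi$ be a bounded function on $[P]$, supported on a compact range of $|\det|$. If $\varphi$ vanishes on $\cS$, then $\int_{N(\A)\bs P(\A)}\bW\,W_\varphi=0$.
\end{proposition}

\begin{proof}
Let $N'$ be the unipotent radical of the standard parabolic subgroup of type $(n+1,1,\dots,1)$. Put
\[
\bW_1(p)=\sum_{\gamma\in N_n(F)\bs G_n(F)}\bW(\gamma p),\qquad \varphi_1(p)=\int_{[N']}\varphi(up)\bar\psi(u)\,du .
\]
The function $\bW_1$ is left $P_{n+1}(F)$-invariant, and its Fourier expansion along $P_{n+1}$ has no degenerate terms. By Parseval, the integral in question equals
\[
\int_{P_{n+1}(F)N'(\A)\bs P(\A)}\bW_1\varphi_1 .
\]
The set where $\bW_1\neq0$ is stable under $N'(\A)$, so it suffices to show that it is contained in $\cS$.

If $\bW_1(p)\ne0$, then $p=u'\left(\begin{smallmatrix}h&x\\0&1\end{smallmatrix}\right)k$ with $u'\in N'(\A)$, $h\in G_n(\A)$, $x\in\A^n$ and $k\in\prod\Omega_v$. Write $\prod_vf_v$ in the form \eqref{eq:f}, and group the $\gamma$ according to $\ell=e_n\gamma$. Then $\bW_1(p)$ is a multiple of
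\[
\sum_i\sum_{\ell\in F^n\smallsetminus0}\bar\psi(\ell x)\Phi_i(\ell h)\sum_{\gamma'\in N_n(F)\bs P_n(F)}W_i(\gamma'\gamma_\ell h),\qquad e_n\gamma_\ell=\ell .
\]
Let $\Psi_i\in\pi$ be the automorphic form with Whittaker function $W_i$. When $\Phi_i(\ell h)\ne0$, the innermost sum equals $\Psi_i(\gamma_\ell h)=\Psi_i(h)$. Indeed, the degenerate terms in the Fourier expansion vanish, by (F1) and the last assertion of Proposition \ref{prop:S}.

Since $\Phi_i(0)=0$, Poisson summation in $\ell$ turns the expression into
\[
|\det h|^{-1}\sum_{y\in F^n}\sum_i\Psi_i(h)\,\hat\Phi_i\bigl(h^{-1}(y-x)\bigr).
\]
So for some $y\in F^n$, the column $w=h^{-1}(y-x)$ lies in the Fourier support of every $f_v$. Let $u$ be the column $(y,1,0,\dots,0)\in F^m$. It is fixed by $N'$, so
\[
c\,p^{-1}u=k^{-1}(cw,\,c,\,0,\dots,0).
\]
For $v\notin S$ this visibly lies in $\mathcal Y_v$. For $v\in S$ we have $\val c_v\ge n(k_v+1)\ge b+rn$. Together with Proposition \ref{prop:S}, this gives $(cw,c,0,\dots,0)\in(1+I_b)e_1^*=Ke_1^*$. This set is stable under $k^{-1}$, which completes the proof.
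\end{proof}

\section{Growth bounds for Eisenstein series}\label{sec:Eis}

\subsection{Construction}
Let $M_1,\dots,M_m$ satisfy
\begin{equation}\label{eq:M}
C^{-\rho}\ll M_i\ll C^{1/2+\rho},
\end{equation}
and write $M_J=\prod_{i\in J}M_i$ and $X=\prod_iM_i$. Let $H$ be the Mellin transform of a fixed nonzero, nonnegative element of $C_c^\infty(\mathbb R_{>0})$. Put
\[
\beta_0(s)=\prod_{i<j}(s_i-s_j)^2\prod_iH(s_i),\qquad \beta(s)=\beta_0(s)\sum_{\sigma\in S_m}\prod_iM_{\sigma(i)}^{s_i}.
\]
Let $\Lambda(s)=\prod_{i<j}\prod_{v\notin S}\zeta_v(1+s_j-s_i)$. Since $S\ne\emptyset$, its only poles lie on the hyperplanes $s_i=s_j$. Hence $\beta\Lambda$ is entire and decays rapidly in vertical strips. With $\phi_s=\prod_v\phi_{s,v}$, define
\[
\phi=\int\beta(s)\Lambda(s)\phi_s\,ds,\qquad E(g)=\sum_{\gamma\in B^-(F)\bs G(F)}\phi(\gamma g).
\]
The pseudo-Eisenstein series $E$ is rapidly decreasing (see \cite[II.1]{MW}) and is supported on $|\det g|\asymp1/X$. It is invariant under central ideles of norm one. It is also right-invariant under $1+I_a$ for $v\in S$, and under the maximal compact subgroup for $v\notin S$. Its Whittaker function is
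\[
W_E=\int\beta(s)\prod_vW_{s,v}\,ds .
\]

The Eisenstein series attached to $\Lambda(s)\phi_s$ has Whittaker function $\prod_vW_{s,v}$, which is symmetric in $s$. The Whittaker map is injective on $I(s)$ for unitary $s$. So the functional equation shows that the standard intertwining operator attached to $\sigma\in S_m$ sends $\Lambda(s)\phi_s$ to $\Lambda(\sigma s)\phi_{\sigma s}$. Since $\beta$ is symmetric, we conclude that
\begin{equation}\label{eq:W}
\phi\text{ is fixed by all standard intertwining operators.}
\end{equation}

\subsection{Main statement}
Let $L$ be a family of lattices as in \S\ref{sec:Whit}, with $\nu_{v,i}\ll k_v$. Let $\mathcal B(L)$ be the product of $L_v$ at $v\in S$, of $\oo^m$ at the other finite places, and of a large fixed ball at the archimedean places. We regard it as a set of rows or of columns, using the identifications of \S\ref{sec:Whit}. For an idele $y$ with $|y|=C^{O(1)}$, put
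\begin{align*}
\Theta(g;y,L)&=\#\{\text{rows }x\in F^m\smallsetminus0:\ y\,xg\in\mathcal B(L)\},\\
\Theta^*(g;y,L)&=\#\{\text{columns }u\in F^m\smallsetminus0:\ y\,g^{-1}u\in\mathcal B(L)\}.
\end{align*}
For a function $\varphi$ on $[G]$, write $\langle\varphi\rangle=\omega^{-1}\int_{[G]}|E|^2\varphi$.

\begin{theorem}\label{thm:eis}
We have $\langle1\rangle\lec1$. Moreover, with $J$ ranging over the nonempty subsets of $\{1,\dots,m\}$,
\[
\langle\Theta(\cdot\,;y,L)\rangle\lec\sum_JM_J\,|y|^{-\#J}\vol_{\#J}(L),\qquad
\langle\Theta^*(\cdot\,;y,L)\rangle\lec\sum_JM_J^{-1}|y|^{-\#J}\vol_{\#J}(L).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:W}, the Borel constant term of $E$ is $m!\,\phi$, so $\|E\|^2=m!\,\|\phi\|^2$. For unitary $s$ and $v\in S$ we have $\|\phi_{s,v}\|^2\asymp\omega_v$. Plancherel's theorem now gives the first claim.

The involution $g\mapsto w_0{}^tg^{-1}w_0$ preserves $N$, $B^-$ and $K$, and exchanges $\Theta$ and $\Theta^*$. It carries $E$ to the same construction with $\psi$ replaced by $\bar\psi$ and $\beta(s)$ by $\beta(-s)$. The argument below uses only that $M_i=C^{O(1)}$, so it suffices to treat $\Theta$. By central invariance, we may assume that $y$ is archimedean. We majorize $\Theta$ by a multiple of $\sum_{x\ne0}\Phi(xg)$, where $\Phi$ is factorizable and is a dilated Gaussian at infinity.

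\emph{Step 1: unfolding.} Unfold $\int|E|^2\sum_{x\ne0}\Phi(xg)|\det g|$ to $P(F)\bs G(\A)$, and apply Parseval along successive columns. This gives one term for each $1\le j\le m$. The $j$-th term involves the constant term of $E$ along the upper parabolic subgroup of type $(m-j,j)$, followed by the Whittaker coefficient in the last block.

Conjugate by the permutation that interchanges the two blocks. The parabolic subgroup becomes the lower one with Levi factor $G_j\times G_{m-j}$, and $e_m$ becomes $e_j$. By \eqref{eq:W}, the coefficient in question is a constant multiple of the pseudo-Eisenstein series on $G_{m-j}$ attached to
\[
J_j\phi(g)=\int_{N_j(\A)}\phi(ug)\bar\psi(u)\,du .
\]
We integrate its square over $[G_{m-j}]$, using \eqref{eq:W} once more. The $j$-th term then becomes a constant multiple of
\begin{equation}\label{eq:jth}
\int_{A'(F)N_j(\A)U'(\A)\bs G(\A)}|J_j\phi(g)|^2\,\Phi(e_jg)|\det g|\,dg .
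\end{equation}
Here $A'$ is the diagonal torus of the block $G_{m-j}$, and $U'$ is the group of lower unipotent matrices with trivial $G_j$-block.

\emph{Step 2: Mellin expansion.} In the integral defining $J_j\phi$, move the contours to $\Re s_i=\rho$ for $i\le j$ and to $\Re s_i=-\frac12$ for $i>j$. Let $\Lambda_j$ be the rank $j$ analogue of $\Lambda$. No poles are crossed, since $\beta\Lambda/\Lambda_j$ and $\Lambda_jJ_j\phi_s$ are entire. On the new contour $\beta\Lambda/\Lambda_j$ decays rapidly, and its square is $\lec\sum_{\#J=j}M_J/X$.

Apply Plancherel's theorem along $A'$ and Minkowski's inequality in $s_1,\dots,s_j$. Then \eqref{eq:jth} is
\[
\lec\sum_{\#J=j}\frac{M_J}{X}\ \sup_s\int_{A'(\A)N_j(\A)U'(\A)\bs G(\A)}|\Lambda_jJ_j\phi_s(g)|^2\,\Phi(e_jg)|\det g|\,dg .
\]
The last integral is an Euler product.

\emph{Step 3: local factors.} By the Iwasawa decomposition and \eqref{eq:stade} in rank $j$, the places outside $S$ contribute $\lec|y|^{-j}$.

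For $v\in S$ use the coordinates $g=hu$, where $h\in N_j\bs G_j$ and $u$ lies in the group $N''\subset N$ of matrices with trivial $G_j$-block. By the Iwahori factorization, $J_j\phi_{s,v}(hu)$ vanishes unless $u\in K$. In that case, up to the modular factor that cancels against the measure,
\[
|J_j\phi_{s,v}(hu)|=\vol(K\cap N'')^{-1}\,|W^{(j)}(h)|,
\]
where $W^{(j)}$ is the rank $j$ version of $W_{s,v}$.

The first $j$ coordinates of $e_jhu$ are those of $e_jh$. So $\Phi(e_jhu)\neq0$ forces $e_jh$ into the lattice $\bigoplus_{i\ge m-j}\mathfrak p^{\nu_{v,i}}e_{m-i}$. The function $W^{(j)}$ is $|\det|^{\rho}$ times a Whittaker function of a unitary representation. By Lemma \ref{lem:sec}, the latter has squared norm $\asymp\vol(K\cap N_j)^{-1}$. By smoothness, $|\det h|\le q_v^{O(k_v)}$ on the support of the integrand. Now \eqref{eq:kir} bounds the local factor by
\[
\ll\ q_v^{O(\rho k_v)}\,\frac{\prod_{i\ge m-j}q_v^{-\nu_{v,i}}}{\vol(K\cap N'')\vol(K\cap N_j)}
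\ =\ q_v^{O(\rho k_v)}\,\omega_v\prod_{i\ge m-j}q_v^{-\nu_{v,i}} .
\]
Multiplying the local bounds, and recalling that $|\det g|\asymp1/X$ on the support of $E$, we obtain the theorem.
\end{proof}

\section{Counting lattice points near the graph of inversion}\label{sec:count}

Let $\mathcal T$ be the set of archimedean ideles with all archimedean components in $[1,2]$. Let $\mathcal U\subset\A^m$ be the set of rows $e_mtk$, where $t\in\mathcal T$, the component $k_v$ lies in $1+I_a$ for $v\in S$, and $k_v$ lies in the maximal compact subgroup for $v\notin S$. Thus $\vol(\mathcal U)\asymp1/\cN$.

For $g\in G(\A)$, let $\mathcal A(g)$ be the set of $x\in F^m$ with the following two properties.
\begin{enumerate}
\item $xg\in\mathcal U$. For $v\in S$ we then write $(xg)_v=e_mz_v$, with $z_v\in1+I_a$.
\item There is a column $u(x)\in F^m$ such that $(c\,g^{-1}u(x))_v$ lies in $\mathcal Y_v$ for $v\notin S$, and in $(z_v^{-1}+I_b)e_1^*$ for $v\in S$.
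\end{enumerate}

\begin{lemma}\label{lem:ord}
If $h,h'\in I_a$ and $hh'\in I_b$, then $\ord h+\ord h'\ge b$.
\end{lemma}

\begin{proof}
Lift $h$ and $h'$ to polynomials of degree less than $m$. On the polynomial ring, $\ord$ is a Gauss valuation and is therefore additive. In the product, the monomials of degree less than $m$ have $\ord\ge b$ by hypothesis. Those of degree at least $m$ have $\ord\ge2a+\lambda=b$.
\end{proof}

\begin{lemma}\label{lem:sidon}
If $\Theta^*(g;c,I_{2a})=0$, then, with $t$ running over all profiles,
\[
\#\mathcal A(g)^2\le2\bigl(1+\Theta(g;1,I_a)\bigr)\Bigl(1+\sum_t\Theta(g;1,L_t)\Bigr).
\]
\end{lemma}

\begin{proof}
Write $\mathcal A=\mathcal A(g)$, and let $\mathcal E$ be the number of solutions of $x_1+x_2=x_3+x_4$ in $\mathcal A$. The set $\mathcal A-\mathcal A$ has at most $1+\Theta(g;1,I_a)$ elements. So Cauchy--Schwarz gives
\[
\#\mathcal A^4\le\bigl(1+\Theta(g;1,I_a)\bigr)\mathcal E .
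\]

Take a solution, and put $w=u(x_1)+u(x_2)-u(x_3)-u(x_4)$. At $v\in S$, let $z_i$ correspond to $x_i$, and put $h=z_3-z_1$ and $h'=z_4-z_1$. Both lie in $I_a$. Since $z_1+z_2=z_3+z_4$,
\[
c\,g^{-1}w\equiv\frac1{z_1}+\frac1{z_2}-\frac1{z_3}-\frac1{z_4}=\frac{(z_1+z_2)\,hh'}{z_1z_2z_3z_4}\pmod{I_b}.
\]
The right side lies in $I_{2a}$, which contains $I_b$. Hence $c\,g^{-1}w\in\mathcal B(I_{2a})$, and the hypothesis forces $w=0$.

Since $a>\val2$, the element $z_1+z_2$ is twice a unit of the ring $I_0$. So $2h\cdot h'\in I_b$. We have $\ord\geq a$ on $I_a$, so Lemma \ref{lem:ord} gives
\[
\min(\ord2h,\,b-a)+\min(\ord h',\,b-a)\ge b .
\]
Multiply by $\log q_v$ and sum over $v\in S$. It follows that one of the vectors $2(x_3-x_1)$ and $x_4-x_1$ is either zero or counted by $\Theta(g;1,L_t)$ for some profile $t$. That vector and two elements of $\mathcal A$ determine the solution. Therefore
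\[
\mathcal E\le2\,\#\mathcal A^2\Bigl(1+\sum_t\Theta(g;1,L_t)\Bigr),
\]
and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:count}
We have $\langle\#\mathcal A\rangle\lec B^{m/22}D^{O(\eta m)}$.
\end{proposition}

\begin{proof}
Abbreviate
\[
\Theta_0=1+\Theta(\cdot\,;1,I_a),\qquad\Theta_1=1+\sum_t\Theta(\cdot\,;1,L_t),\qquad\Theta_2=\Theta^*(\cdot\,;c,I_{2a}).
\]
Let $I_a^\perp$ be the lattice of columns dual to $e_mI_a$. If $I_a$ has exponents $\nu_i$, then $I_a^\perp$ has exponents $-\nu_{m-1-i}$. Thus $\cN^{-1}\vol_j(I_a^\perp)=\vol_{m-j}(I_a)$. Put $\Theta_3=\Theta^*(\cdot\,;1,I_a^\perp)$.

Apply Poisson summation to a majorant whose archimedean Fourier transform has compact support. On the support of $E$ this gives $\Theta_0\ll(X/\cN)(1+\Theta_3)$. We use Lemma \ref{lem:sidon} where $\Theta_2=0$, and the trivial bound $\#\mathcal A\le\Theta_0$ elsewhere. The result is
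\[
\#\mathcal A\ll(\Theta_0\Theta_1)^{1/2}+\frac X\cN\,\Theta_2+\frac X\cN\,\Theta_3 .
\]
Theorem \ref{thm:eis}, the upper bound in \eqref{eq:M} and Lemma \ref{lem:par} give
\begin{align*}
\langle\Theta_0\rangle&\lec\sum_{j=0}^m\cV_j(I_a)\ll B^{m/11}D^{O(\eta m)},\\
\langle\Theta_1\rangle&\lec1+\sum_t\sum_{j=1}^m\cV_j(L_t)\lec D^{O(\eta m)},\\
\frac X\cN\langle\Theta_2\rangle&\lec\frac1\cN\sum_JM_{J^c}\,C^{\#J}\vol_{\#J}(I_{2a})\lec\cV_m(I_a)\sum_{j=1}^m\cV_j(I_{2a})\ll B^{m/22}D^{O(\eta m)},\\
\frac X\cN\langle\Theta_3\rangle&\lec\sum_JM_{J^c}\vol_{m-\#J}(I_a)\lec\sum_{j=0}^{m-1}\cV_j(I_a)\ll1 .
\end{align*}
We conclude by applying Cauchy--Schwarz to $\langle(\Theta_0\Theta_1)^{1/2}\rangle$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Normalization}
Fix $A$ large in terms of $\rho$, and let
\[
\mathfrak L_0=\sup_{t\in\mathbb R}\,|L(\pi,\tfrac12+\rho+it)|\,(1+|t|)^{-A}.
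\]
The functional equation and Phragm\'en--Lindel\"of give $L(\pi,\frac12)\ll C^{\rho/2}\mathfrak L_0$. We may therefore assume that $\mathfrak L_0\ge1$. By the convexity bound, the supremum is then attained at some $t_0\ll C^\rho$.

Replace $\pi$ by $\pi\otimes|\cdot|^{it_0}$. This preserves $D$ and changes $C$ by a factor $C^{O(\rho)}$. All constructions of the previous sections are applied to this new $\pi$. It suffices to bound
\[
\mathfrak L:=|L(\pi,\tfrac12+\rho)|\ge\mathfrak L_0 ,
\]
and we know that $|L(\pi,\frac12+\rho+it)|\le\mathfrak L(1+|t|)^A$. Another application of Phragm\'en--Lindel\"of gives
\begin{equation}\label{eq:PL}
L(\pi,\tfrac12+\sigma+it)\ll\mathfrak L\,\max(1,C^{(\rho-\sigma)/2})\,(1+|t|)^{O_\rho(1)}\qquad(0\le\sigma\le2).
\end{equation}

\subsection{Lower bound for the period}
Consider
\[
\mathcal I=\int_{\mathcal T}\int_{N(\A)\bs P(\A)}\bW(p)\,W_E(pt)\,dp\,d^\times t .
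\]
We compute the local integrals $\int\bW_vW_{s,v}$. At a finite place $v\notin S$, formula \eqref{eq:schur} and Cauchy's identity give $\prod_iL(\pi_v,1+s_i)$. At $v\in S$, Lemma \ref{lem:sec} gives a constant $\asymp\omega_v$, and $L(\pi_v,s)=1$. Set
\[
Z(s)=\int_{\mathcal T}|t|^{s_1+\dots+s_m}\,d^\times t\ \prod_{v\mid\infty}Z_v(s).
\]
Shifting contours and using symmetry in $s$, we find that
\begin{equation}\label{eq:IJ}
\omega X^{-1/2}|\mathcal J|\lec|\mathcal I|,\qquad
\mathcal J:=\int_{\Re s=s^\circ}\beta_0(s)Z(s)\prod_iL(\pi,1+s_i)\,M_i^{s_i-s_i^\circ}\,ds .
\end{equation}

\begin{lemma}\label{lem:lower}
There exist $M_i$ satisfying \eqref{eq:M} for which $|\mathcal J|\gg\mathfrak L^m(\log C)^{-m^2}$.
\end{lemma}

\begin{proof}
Write $s=s^\circ+it$ with $t\in\mathbb R^m$. As a function of $(\log M_i)_i$, the integral $\mathcal J$ is the Fourier transform of
\[
\mathcal G(t)=\beta_0(s)Z(s)\prod_iL(\pi,1+s_i).
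\]
By \eqref{eq:PL} and Cauchy's estimate, $L'(\pi,1+s_i)\ll\mathfrak L\log C$ for $|t|\le1$. We also have $|Z(s^\circ)|\gg1$, and $Z$ has bounded derivatives near $s^\circ$. So on a box $|t_i|\le c_1/\log C$, with $c_1>0$ small,
\[
\mathcal G(t)=\mathcal G_0\prod_{i<j}(t_i-t_j)^2\,(1+O(c_1)),\qquad|\mathcal G_0|\gg\mathfrak L^m .
\]
Let $\Upsilon\geq0$ be a fixed bump function rescaled to this box. Then $|\int\mathcal G\Upsilon|\gg\mathfrak L^m(\log C)^{-m^2}$ and $\|\hat\Upsilon\|_1\ll1$. The required lower bound therefore holds for some $(M_i)$.

Moving $\Re s_i$ to the left by $\rho/2$, or to the right by $\rho$, and applying \eqref{eq:PL}, we get
\[
\mathcal J\ll\mathfrak L^m\min\bigl((C^{1/2}/M_i)^{\rho/2},\,M_i^{\rho}\bigr).
\]
Comparing this with the lower bound yields \eqref{eq:M}.
\end{proof}

\subsection{Finishing the proof}
We use these $M_i$. By Proposition \ref{prop:supp}, we may replace $E(pt)$ by $1_\cS(p)E(pt)$ in the definition of $\mathcal I$. Cauchy--Schwarz, \eqref{eq:bessel} and \eqref{eq:norm} then give
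\[
|\mathcal I|^2\lec\omega\int_{\mathcal T}\int_{[P]}1_\cS(p)\,|E(pt)|^2\,dp\,d^\times t .
\]
For $x=e_mtk\in\mathcal U$, take $g_x=tk$, so that $E(pg_x)=E(pt)$. If $p\in\cS$, then $e_m\in\mathcal A(pg_x)$. Indeed, at $v\in S$ the element $k_v=z_v$ satisfies $z_v^{-1}(1+I_b)=z_v^{-1}+I_b$. At the other places, $g_x^{-1}$ maps $\mathcal Y_v$ into itself. Hence \eqref{eq:unfold} gives
\[
\frac1\cN\int_{\mathcal T}\int_{[P]}1_\cS(p)\,|E(pt)|^2\,dp\,d^\times t\ll\int_{[G]}|E|^2\,\#\mathcal A(g)\,|\det g|\,dg\ll\frac\omega X\,\langle\#\mathcal A\rangle .
\]
Combining this with \eqref{eq:IJ} and Lemma \ref{lem:lower}, we obtain $\mathfrak L^{2m}\lec\cN\langle\#\mathcal A\rangle$.

Lemma \ref{lem:par}(1) says that $\cN\asymp C^{m/2}B^{-m/11}D^{O(\eta m)}$. So Proposition \ref{prop:count} gives
\[
\mathfrak L^{2m}\lec C^{m/2}B^{-m/22}D^{O(\eta m)}.
\]
Since $B=D^{1/4-\eta/2}$ and $\eta\asymp n^{-1/2}$, we conclude that
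\[
L(\pi,\tfrac12)\ll C^{1/4+O(\rho)}D^{-1/176+O(n^{-1/2})},
\]
with an absolute constant in $O(n^{-1/2})$. Taking $n_0$ large and $\rho$ small proves Theorem \ref{thm:main}. \qed

\appendix
\section{Two elementary lemmas}

\begin{proof}[Proof of Lemma \ref{lem:par}]
Put $Q=\prod_{v\in S}q_v^{r_v}$, so that $Q\geq B^2\ge D^{1/3}$ and $Q\le D^{3/2}$. Define
\[
\Xi(m,\eta)=\sum_{v\in S}\Bigl((m-1)r_v+1+\tfrac5{11}b_v\Bigr)\log q_v .
\]
This lies between $(m-1)\log Q$ and $m\log Q$.

Let $\eta_0=n^{-1/2}$. For $m\ge n+2$ and $n$ large,
\[
\Xi(m,\eta_0)-\Xi(m,2\eta_0)\ge(m-1)\eta_0\log D\ge\tfrac32\log D ,
\]
while raising $m$ by one raises $\Xi$ by at most $\frac32\log D$. So the intervals $[\Xi(m,2\eta_0),\Xi(m,\eta_0)]$ with $m\geq n+2$ cover $[\Xi(n+2,2\eta_0),\infty)$. We also have
\[
\log C\ge n\sum_{v\in S}(1+k_v)\log q_v\ge\tfrac43n\log Q\ge(n+2)\log Q .
\]
Hence there are $m\geq n+2$ and an irrational $\eta\in[\eta_0,2\eta_0]$ with $|\Xi(m,\eta)-\log C|\le1$. In particular $Q^{m-1}\ll C\ll Q^m$, and $m\ll1/\eps_0$.

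Next we control the rounding errors. Let $\gamma$ be $r$ or $r-\lambda/m$. Then $2\gamma\equiv-\gamma'\pmod1$ for some $\gamma'\in[2k_v\eta,4k_v\eta]$. The sawtooth function $\lceil y\rceil-y-\frac12$ has mean zero and bounded variation on each period. Sum it over $y=y_0+\gamma i$, with $i$ in an interval of length at most $m$. Separating even and odd $i$ and comparing with an integral, we see that the sum is
\[
O(\gamma'm+1/\gamma'+1)=O(k_v\eta m).
\]
So in computing $\vol_m$ of $I_a$, $I_{2a}$ or $L_t$, we may replace each $\lceil y\rceil$ by $y+\frac12$, at the cost of a factor $D^{O(\eta m)}$.

With this replacement,
\[
\log\cN=\sum_v\bigl(ma_v+\tbinom m2r_v+\tfrac m2\bigr)\log q_v=\tfrac m2\,\Xi(m,\eta)-\tfrac m{11}\log B .
\]
This is (1) for $j=m$. The index of $I_{2a}$ in $I_a$ is $B^{3m/22}$, which gives (2) for $j=m$. The logarithm of the index of $L_t$ in $I_a$ is
\[
\sum_v\log q_v\sum_{i<m}\max\Bigl(0,\,t_v-a_v-\frac{\lambda_vi}m\Bigr)
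\ge\frac m2\sum_v\Bigl(\frac{t_v-a_v}{\lambda_v}\Bigr)^2\lambda_v\log q_v .
\]
For a profile, the mean of $(t_v-a_v)/\lambda_v$ with weights $\lambda_v\log q_v$ is at least $\frac12$. By Jensen's inequality, the last sum is at least $\frac m8\sum_v\lambda_v\log q_v=\frac m{11}\log B$. This gives (3) for $j=m$.

For each of these lattices, $\nu_{v,i}$ is nondecreasing in $i$. Hence $\log\cV_j$ is convex in $j$, and it remains only to check endpoints. For (2) and (3), note that
\[
\cV_1\le C^{1/2}Q^{-(m-1)}\ll Q^{1-m/2}\le B^{-m/22}.
\]
For (1), we have $\cV_0=1$ and
\[
\cV_{m-1}(I_a)\le\cV_m(I_a)\,Q\,C^{-1/2}\ll Q^{m/10+1-(m-1)/2}\le1 . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:uniform}
If $\pi_v$ is uniform at depth $\mathfrak p^{2e}$, then every member of its supercuspidal support has depth $2e-1$. In particular $C(\pi_v)=q_v^{2en}$.
\end{lemma}

\begin{proof}
By hypothesis, $\pi_v$ contains a nonzero vector $\varphi$ on which $1+\mathfrak p^{2e-1}M_n(\oo)$ acts by $1+x\mapsto\psi(\varpi^{-2e}\operatorname{tr}x\tau)$, where $\tau$ is invertible modulo $\mathfrak p$. Embed $\pi_v$ in the representation induced from supercuspidal representations $\rho_1,\dots,\rho_l$. After translating $\varphi$ by $G_n(\oo)$ and conjugating $\tau$, we may assume that $\varphi(1)\ne0$.

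The character must then be trivial on the unipotent radical. So $\tau$ is block triangular modulo $\mathfrak p$, and its diagonal blocks are invertible. The vector $\varphi(1)$ shows that each $\rho_i$ contains the character attached to the $i$-th block. This character is an unrefined minimal $K$-type of depth $2e-1$, so $\rho_i$ has depth $2e-1$ by \cite[Theorem 5.2]{MP}.
\end{proof}

Since $q_v^{2e-1}\ge(q_v^{2e})^{1/2}$, Corollary \ref{cor:HN} follows from Lemma \ref{lem:uniform} and Theorem \ref{thm:main}.

\end{document}
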